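\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\sfM}{\mathsf{M}}
\newcommand{\sfW}{\mathsf{W}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ol}{\overline}

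\title[The elliptic Ruijsenaars system with many particles]
{The elliptic Ruijsenaars system with many particles,\\ Hilbert schemes and giant gravitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the $n\to\infty$ limit of the $n$-particle elliptic Ruijsenaars system. For all $0<q<1$ and $0<p<t<1$, and up to errors exponentially small in $n$, the system splits into two copies of the commutative algebra $\calM(p)$ of Feigin, Hashizume, Hoshino, Shiraishi and Yanagida, whose spectrum is described by the quantum $K$-theory of the Hilbert schemes of points on $\bbC^2$. We also prove the conjecture of these authors on the formal eigenvalues. For the elliptic Calogero--Sutherland model we obtain the low-lying spectrum, up to $O(1/n)$, from the operator of Okounkov and Pandharipande. Finally we compute all finite $n$ corrections to the traces of the Baxter operator. This proves, as an identity of formal series, the giant graviton expansion conjectured by Gaiotto and Lee for the full superconformal index of $\mathcal N=4$ $U(n)$ Yang--Mills theory.
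\end{abstract}

\maketitle

\section{Introduction}

This paper identifies the limit of the elliptic Ruijsenaars system as the number $n$ of particles grows. In \cite{FHHSY}, an elliptic shuffle algebra was used to construct a commutative algebra $\calM(p)$ of operators on the Fock space. For $p=0$ these are the Macdonald operators in infinitely many variables, and they restrict to the $n$-particle operators. For $p\neq0$ the restriction argument breaks down, and the relation between the two systems was left as a conjecture on formal series in $p$. We prove that conjecture (Theorem \ref{thm:formal}). Our main result (Theorem \ref{thm:main}) is its non-perturbative form, which covers the eigenfunctions and all the commuting operators. We then treat the non-relativistic model (Theorem \ref{thm:CS}) and the exact dependence of traces on $n$ (Theorem \ref{thm:GG}).

\subsection{The Ruijsenaars operators and the algebra $\calM(p)$}
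Write $(z;p)_\infty=\prod_{i\ge0}(1-zp^i)$ and $(z;p,q)_\infty=\prod_{i,j\ge0}(1-zp^iq^j)$. The following notation is fixed throughout:
\begin{gather*}
\theta(z)=(z;p)_\infty(p/z;p)_\infty,\qquad
\Gamma(z)=\frac{(pq/z;p,q)_\infty}{(z;p,q)_\infty},\qquad s=\frac{pq}{t},\\
\alpha_k=\frac{1-t^k}{k(1-p^k)(1-q^k)},\qquad w_k=(1-s^k)\alpha_k,\qquad
\kappa=\frac{(t;p)_\infty(s;p)_\infty}{(p;p)_\infty(pq;p)_\infty}.
\end{gather*}

\begin{dfn}[Operators $D_r$]
With $T_{q,x_i}:x_i\mapsto qx_i$, set
\[
D_r=\sum_{\substack{I\subset\{1,\dots,n\}\\ \#I=r}}\ \prod_{i\in I,\,j\notin I}
\frac{\theta(tx_j/x_i)}{\theta(x_j/x_i)}\prod_{i\in I}T_{q,x_i}^{-1}.
\]
Let $\ol D_r=D_{n-r}D_n^{-1}$ be the conjugate of $D_r$ by $x\mapsto x^{-1}$. These difference operators commute \cite{R1}.
\end{dfn}

Let $\calF=\bbC[X_1,X_2,\dots]$, $\ol\calF=\bbC[X_{-1},X_{-2},\dots]$ and $\calP=\calF\otimes\ol\calF$, graded by $\deg X_{\pm k}=k$. We write $\calP_{m,m'}=\calF_m\otimes\ol\calF_{m'}$ and $\partial_k=\partial/\partial X_k$. An element of $\calP$ is also regarded as a function of $x$ through $X_k=x_1^k+\dots+x_n^k$. Sums and products over $k$ run over $k\ge1$ unless stated otherwise.

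\begin{dfn}[Operators $E_r$]
Set
\begin{align*}
\eta(z)&=\exp\Bigl(\sum_k(1-q^k)w_kX_kz^{-k}\Bigr)\exp\Bigl(\sum_k(q^{-k}-1)z^k\partial_k\Bigr),\\
E_r&=\frac1{r!}\biggl[\prod_{h\ne l}
\frac{(z_h/z_l;p)_\infty(pqz_h/z_l;p)_\infty}{(tz_h/z_l;p)_\infty(sz_h/z_l;p)_\infty}
:\eta(z_1)\cdots\eta(z_r):\biggr]_1 .
\end{align*}
Here $:\ :$ puts the derivatives on the right, and $[\ ]_1$ is the constant term on $|z_h|=1$. Each $E_r$ preserves $\calF_m$. It acts on $\ol\calF$ by renaming $X_k$ as $X_{-k}$.
\end{dfn}

\begin{rmk}\label{rmk:Bethe}
Our $q,t,z$ are the inverses of those of \cite[\S4]{FHHSY}. After this change, $D_1$ is their $t^{1-n}D_n^1(p)$, and $E_r$ is a multiple of their generator $\calO_p(\epsilon_r)$ of $\calM(p)$. For generic parameters, Feigin, Jimbo, Miwa and Mukhin \cite{FJMM} found the eigenvalues of $E_1$ on $\calF_m$. They are $1-(1-q^{-1})(1-t)\sum_{i=1}^ma_i$, where
\[
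\frac{a_i-1}{a_i-q/t}\prod_{j\ne i}
\frac{(a_i-q^{-1}a_j)(a_i-ta_j)(a_i-qt^{-1}a_j)}{(a_i-qa_j)(a_i-t^{-1}a_j)(a_i-q^{-1}ta_j)}=p .
\]
These are the Bethe equations of the quantum $K$-theory of $\mathrm{Hilb}^m(\bbC^2)$ \cite{AO}. They are not used in our proofs.
\end{rmk}

For the next statement let $q,t$ be indeterminates and $\bbF=\bbQ(q,t)$. Let $P_\lambda$ be the Macdonald function of a partition $\lambda$. Denote by $\varepsilon_\lambda(p,n)$ and $e_\lambda(p)$ the eigenvalues in $\bbF[[p]]$ of $D_1$ and of $E_1$ on their eigenvectors of the form $P_\lambda+O(p)$.

\begin{thm}\label{thm:formal}
There are rational functions $\varepsilon_{\lambda,j}(u)\in\bbF(u)$, regular at $u=0$, with the following properties. For each $j$ and all large $n$, the coefficient of $p^j$ in $\kappa\,\varepsilon_\lambda(p,n)$ is $\varepsilon_{\lambda,j}(t^n)$. Moreover $\sum_jp^j\varepsilon_{\lambda,j}(0)=e_\lambda(p)$. In particular, as $t^n\to0$,
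\[
\lim_{n\to\infty}\kappa\,\varepsilon_\lambda(p,n)=e_\lambda(p),
\]
which is Conjecture 4.11 of \cite{FHHSY}.
\end{thm}

Theorem \ref{thm:formal} is proved in \S\ref{sec:free}.

\subsection{The limit $n\to\infty$ at finite $p$}
Now let the parameters be real, with
\begin{equation}\label{eq:range}
0<q<1,\qquad 0<p<t<1 .
\end{equation}
Equivalently $0<s<q<1$ and $0<t<1$. No smallness assumption is made.

\begin{dfn}[Hilbert space and Baxter operator]
Let $\calH_n$ be the space of symmetric functions on the torus $\bbT^n$ which are square integrable for
\[
d\mu_n=\frac{\bigl((p;p)_\infty(q;q)_\infty\Gamma(t)\bigr)^n}{n!}
\prod_{i\ne j}\frac{\Gamma(tx_i/x_j)}{\Gamma(x_i/x_j)}\prod_i\frac{dx_i}{2\pi\sqrt{-1}\,x_i}.
\]
The \emph{momentum} of a homogeneous function is its degree. For $bc=s$ and $|b|,|c|<1$ set
\[
(Q_bf)(x)=\int K_b(x,y)f(y)\,d\mu_n(y),\qquad
K_b(x,y)=\prod_{i,j}\Gamma(bx_i/y_j)\Gamma(cy_j/x_i).
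\]
We write $Q$ and $K$ for the case $b=c=\sqrt s$.
\end{dfn}

We shall see that $Q$ is a positive operator of trace class. It plays the role of a transfer matrix: the low-lying states are those with the largest eigenvalues of $Q$.

\begin{dfn}[Map $J_n$]
Define $J_n:\calP\to\calH_n$ by $J_nF=\Psi\cdot\sfW F$, where
\[
\Psi=\exp\Bigl(\sum_ks^k\alpha_kX_kX_{-k}\Bigr)=\prod_{i,j}\frac{(pqx_i/x_j;p,q)_\infty}{(sx_i/x_j;p,q)_\infty},\qquad
\sfW=\exp\Bigl(-\sum_kw_k^{-1}\partial_k\partial_{-k}\Bigr).
\]
Give $\calP$ the Hermitian product for which $\|1\|^2=\prod_k(kw_k)^{-1}$ and the adjoint of $X_{\pm k}$ is $w_k^{-1}\partial_{\pm k}$.
\end{dfn}

Put $\varrho_N=s^{N/2}(p;p)_\infty(q;q)_\infty/(t;t)_\infty$. Let $\calH_n^{m,m'}$ be the span of the eigenvectors of $Q$ of momentum $m-m'$ whose eigenvalues lie in the interval $(s^{1/4}\varrho_{m+m'},\,s^{-1/4}\varrho_{m+m'})$.

\begin{thm}\label{thm:main}
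Assume \eqref{eq:range}.

(i) The functions in $\calH_n^{m,m'}$ are holomorphic for $|x_i/x_j|<1/s$. This space has an orthonormal basis of joint eigenfunctions of $Q$ and all the $D_r,\ol D_r$.

(ii) There is $\delta=\delta(p,q,t)>0$ with the following property. For fixed $m,m'$ and large $n$ there is a unitary isomorphism $\calU_n:\calP_{m,m'}\to\calH_n^{m,m'}$ such that, for each fixed $r$,
\begin{align*}
\calU_n&=J_n+O(e^{-\delta n}),&
\calU_n^{-1}\,\kappa^rD_r\,\calU_n&=E_r\otimes1+O(e^{-\delta n}),\\
\calU_n^{-1}Q\,\calU_n&=\varrho_{m+m'}+O(e^{-\delta n}),&
\calU_n^{-1}\,\kappa^r\ol D_r\,\calU_n&=1\otimes E_r+O(e^{-\delta n}).
\end{align*}

(iii) For fixed $N$ and large $n$, the sum of the $\calH_n^{m,m'}$ with $m+m'\le N$ contains every eigenvector of $Q$ with eigenvalue greater than $s^{1/4}\varrho_N$.
\end{thm}

Theorem \ref{thm:main} is proved in \S\ref{sec:main}. It says that the low-lying joint spectrum converges exponentially fast to that of $\calM(p)\otimes\calM(p)$, with no state missing on either side. For example, up to an exponentially small error, the ground state is the product $\Psi$ and its $D_1$-eigenvalue is $\kappa^{-1}$.

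\begin{rmk}
Koroteev and Sciarappa \cite{KS} proposed, on the basis of gauge theory and low order computations, that the large $n$ limit is governed by the Bethe equations of Remark \ref{rmk:Bethe}. The realization of the Ruijsenaars operators with two families of bosons, which is our starting point, is due to Saito \cite{Sa}. Convergence of the series in $p$ was proved for fixed $n$ and small $p$ by Langmann, Noumi and Shiraishi \cite{LNS}. The idea of diagonalizing the $D_r$ through a compact operator built from the kernel function is due to Ruijsenaars \cite{R2}; see also Rains and Rosengren \cite{RR}. The point of Theorem \ref{thm:main} is the control, uniform in $n$, at every $p$ in the range \eqref{eq:range}.
\end{rmk}

\subsection{The Calogero--Sutherland model and the Okounkov--Pandharipande operator}
Let $\beta>0$, $0\le p<1$ and $x_j=e^{\sqrt{-1}\phi_j}$. Consider the Hamiltonian $-\sum_i\partial_{\phi_i}^2+\beta(\beta-1)\sum_{i\ne j}\wp(\phi_i-\phi_j)$, where $\wp$ has real period $2\pi$ and nome $p$. After conjugation by $\prod_{i<j}|x_i-x_j|^\beta$ and removal of a constant, it becomes $H=L+V$ with
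\[
L=\sum_i(x_i\partial_{x_i})^2+\beta\sum_{i<j}\frac{x_i+x_j}{x_i-x_j}(x_i\partial_{x_i}-x_j\partial_{x_j}),\qquad
V=2\beta(1-\beta)\sum_k\frac{kp^k}{1-p^k}X_kX_{-k}.
\]
We take the self-adjoint closure of $H$ from the symmetric Laurent polynomials, for the probability measure $\nu_n$ on $\bbT^n$ proportional to $\prod_{i<j}|x_i-x_j|^{2\beta}$. On $\calF$ set
\[
\sfM_p=(1-\beta)\sum_kk^2\frac{1+p^k}{1-p^k}X_k\partial_k
+\sum_{k,l\ge1}\bigl(kl\,X_{k+l}\partial_k\partial_l+\beta(k+l)X_kX_l\partial_{k+l}\bigr).
\]
This is $-2\,\sfM(-p,1,-\beta)$, where $\sfM(q,t_1,t_2)$ is the operator of \cite{OP}. Up to a scalar shift, the latter is quantum multiplication by the divisor class on $\mathrm{Hilb}^m(\bbC^2)$.

\begin{thm}\label{thm:CS}
Fix integers $d$ and $N\ge0$. For large $n$, the eigenvalues of $H$ of momentum $d$ below $\beta n(N+\frac12)$ are, with multiplicities,
\[
\beta n(m+m')+\xi+\xi'+e_0+O(1/n),\qquad e_0=2(1-\beta)\sum_k\frac{k^2p^k}{1-p^k}.
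\]
Here $m-m'=d$, $m+m'\le N$, and $\xi,\xi'$ run over the eigenvalues of $\sfM_p$ on $\calF_m$ and $\calF_{m'}$.
\end{thm}

Theorem \ref{thm:CS} is proved in \S\ref{sec:CS}. A field theory with two chiralities for this model was constructed by Berntson, Langmann and Lenells \cite{BLL}.

\subsection{Finite $n$ corrections and giant gravitons}
The traces of the powers of $Q_b$ are unitary matrix integrals of the following type.

\begin{dfn}[Index $I_{\mathbf n}$]
Let $y$ be a finite set of formal variables, and let $B(y)$ be a $d\times d$ matrix over $\bbQ[[y]]$ with $B(0)=1$. Write $y^k$ for the $k$-th powers of these variables. For $\mathbf n\in\bbN^d$, integrate with Haar measure over $\prod_iU(n_i)$:
\[
I_{\mathbf n}(t,B)=\int\exp\Bigl(\sum_k\frac1k\sum_{i,j}\bigl(\delta_{ij}-(1-t^k)B_{ij}(y^k)\bigr)\tr U_i^k\,\tr U_j^{-k}\Bigr)dU .
\]
\end{dfn}

The coefficients of this series in $y$ are rational in $t$ (see \S\ref{sec:GG}), so $t$ may be replaced by $t^{-1}$.

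\begin{thm}\label{thm:GG}
For every $\mathbf n\in\bbN^d$ we have, in $\bbQ((t))[[y]]$,
\[
I_{\mathbf n}(t,B)=\prod_k\frac1{(1-t^k)^d\det B(y^k)}
\sum_{\mathbf r\in\bbN^d}t^{\,\mathbf n\cdot\mathbf r}\,I_{\mathbf r}(t^{-1},B^{-1}).
\]
\end{thm}

By \eqref{eq:exp} below, $\Tr Q_b^d=I_{(n,\dots,n)}(t,B)$ with $B=(1-b\sigma)(1-c\sigma^{-1})/(1-p)(1-q)$, where $\sigma$ is the cyclic permutation matrix. For $d=1$ we denote this integral by $\calI_n(t,b,c;p,q)$. When $tbc=pq$, it is the superconformal index of $\mathcal N=4$ $U(n)$ Yang--Mills theory \cite{KMMR}. Its relation to the Ruijsenaars eigenfunctions is studied in \cite{RH}.

\begin{cor}[Giant graviton expansion]\label{cor:GL}
For every $n\ge0$,
\[
\calI_n(t,b,c;p,q)=\prod_k\frac{(1-p^k)(1-q^k)}{(1-t^k)(1-b^k)(1-c^k)}
\sum_{r\ge0}t^{rn}\,\calI_r(t^{-1},p,q;b,c).
\]
\end{cor}

Theorem \ref{thm:GG} is proved in \S\ref{sec:GG}.

\begin{rmk}
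Corollary \ref{cor:GL} is the conjecture of Gaiotto and Lee \cite{GL}; see also \cite{I2}. We know of no earlier proof for the full index. A specialization was studied with Macdonald polynomials by Hatsuda \cite{Ha}. Murthy \cite{Mu} proved a different expansion by means of Schur functions and free fermions, and our proof follows his scheme with Hall--Littlewood functions in their place. We do not claim convergence for numerical values of $y$, nor do we treat Imamura's triple sum \cite{I1}.
\end{rmk}

\subsection{Plan of the paper}
In \S\ref{sec:free} we express $D_r$ by vertex operators, separate the two Fock spaces and deduce Theorem \ref{thm:formal}. The proof of Theorem \ref{thm:main} occupies \S\ref{sec:main}. Theorems \ref{thm:CS} and \ref{thm:GG} are proved in \S\ref{sec:CS} and \S\ref{sec:GG}, which can be read independently. Appendix \ref{app} contains the estimate on random unitary matrices needed in \S\ref{sec:main}.

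\tableofcontents

\section{Free field realization and proof of Theorem \ref{thm:formal}}\label{sec:free}

\subsection{A contour formula for $D_r$}
Let $S(z)$ be the substitution $X_k\mapsto X_k+(q^{-k}-1)z^k$ for all $k\ne0$. Then $S(x_i)$ acts on functions of the power sums as $T_{q,x_i}^{-1}$. Set
\[
g(z)=\prod_{j=1}^n\frac{\theta(tx_j/z)}{\theta(x_j/z)},\qquad
M(z)=\exp\Bigl(\sum_k(1-q^k)\alpha_k\bigl(X_kz^{-k}-(p/t)^kX_{-k}z^k\bigr)\Bigr),
\]
and
\[
\kappa_0=\frac{\theta(t)}{(p;p)_\infty^2},\qquad
\kappa_1=\frac{\kappa_0}{\kappa}=\frac{(p/t;p)_\infty(pq;p)_\infty}{(p;p)_\infty(s;p)_\infty}.
\]
We use the expansion
\begin{equation}\label{eq:logtheta}
\log\theta(y)=-\sum_k\frac{y^k+(p/y)^k}{k(1-p^k)}\qquad(p<|y|<1).
\end{equation}
Assume \eqref{eq:range}, and fix $R>1$ with $R^2<\min(1/t,\,t/p)$. For $x\in\bbT^n$ and $|z|=R$, formula \eqref{eq:logtheta} gives $g(z)=M(z)$.

\begin{lem}\label{lem:contour}
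Let $\gamma$ be the oriented boundary of the annulus $R^{-1}\le|z|\le R$. For $f=\Psi G$ with $G\in\calP$, and for $x\in\bbT^n$,
\[
\kappa_0^rD_rf=\frac1{r!}\oint_{\gamma^r}\prod_{h\ne l}\frac{\theta(z_h/z_l)}{\theta(tz_h/z_l)}
\prod_hg(z_h)\cdot S(z_1)\cdots S(z_r)f\ \prod_h\frac{dz_h}{2\pi\sqrt{-1}\,z_h}.
\]
\end{lem}

\begin{proof}
We may assume that the $x_i$ are distinct. The series defining $S(z_1)\cdots S(z_r)\Psi$ converges on the annulus, because $sR^2/q<1$. By the choice of $R$, the only poles there are at $z_h=x_i$, and
\[
\operatorname*{Res}_{z=x_i}g(z)\frac{dz}z=\kappa_0\prod_{j\ne i}\frac{\theta(tx_j/x_i)}{\theta(x_j/x_i)}.
\]
The factors $\theta(z_h/z_l)$ prevent two variables from sitting at the same $x_i$. If the $z_h$ sit at the $x_i$ with $i\in I$, the product over $h\ne l$ cancels the factors with $j\in I$. Each $I$ occurs $r!$ times.
\end{proof}

\subsection{Separation of the two Fock spaces}
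The operator $M(z)S(z)$ involves both $\calF$ and $\ol\calF$. A Bogoliubov transformation removes the second space.

\begin{lem}\label{lem:sep}
We have
\begin{multline*}
\prod_{h\ne l}\frac{\theta(z_h/z_l)}{\theta(tz_h/z_l)}\prod_hM(z_h)\prod_hS(z_h)\cdot\Psi\sfW\\
=\kappa_1^r\,\Psi\sfW\cdot\prod_{h\ne l}
\frac{(z_h/z_l;p)_\infty(pqz_h/z_l;p)_\infty}{(tz_h/z_l;p)_\infty(sz_h/z_l;p)_\infty}
\bigl(:\eta(z_1)\cdots\eta(z_r):\otimes1\bigr)
\end{multline*}
on $\calP$, in each degree of homogeneity in $z$. This holds under \eqref{eq:range} for $|z_h|=R$, and also for formal series in $p$.
\end{lem}

\begin{proof}
Put $Z_k=\sum_hz_h^k$. Moving $\Psi$ to the left of $\prod_hS(z_h)$ produces the factor
\[
\exp\Bigl(\sum_ks^k\alpha_k\bigl[(q^{-k}-1)Z_kX_{-k}-(1-q^k)Z_{-k}X_k-q^{-k}(1-q^k)^2Z_kZ_{-k}\bigr]\Bigr).
\]
Since $s/q=p/t$, the first term cancels the $X_{-k}$ in $\prod_hM(z_h)$. The second changes $\alpha_k$ into $w_k$ in the coefficient of $X_k$. The third gives
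\[
\kappa_1^r\prod_{h\ne l}\frac{(pz_h/tz_l;p)_\infty(pqz_h/z_l;p)_\infty}{(pz_h/z_l;p)_\infty(sz_h/z_l;p)_\infty},
\]
which combines with the theta functions into the stated product. We are left with the operator
\[
\exp\Bigl(\sum_k(1-q^k)w_kX_kZ_{-k}\Bigr)
\exp\Bigl(\sum_k(q^{-k}-1)Z_k\partial_k-(1-q^k)Z_{-k}\partial_{-k}\Bigr).
\]
Now $\sfW^{-1}X_k\sfW=X_k+w_k^{-1}\partial_{-k}$, so conjugation by $\sfW$ cancels the $\partial_{-k}$.
\end{proof}

\subsection{Perturbation in $p$}
In this subsection $p$ is formal and the ground field is $\bbF$.

\begin{lem}\label{lem:RS}
Let $\mathcal V$ be a module over a commutative ring $\mathcal R$, and let $A=\sum_jp^jA_j$ with $A_j\in\operatorname{End}\mathcal V$. Suppose that $A_0v=ev$, that $\mathcal Rv$ is free, and that $A_0-e$ is bijective on $\mathcal V/\mathcal Rv$. Then $A$ has an eigenvector $v+O(p)$. Its eigenvalue is unique, and this remains true modulo any power of $p$.
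\end{lem}

\begin{proof}
We have $\mathcal V=\mathcal Rv\oplus\mathcal V'$ with $\mathcal V'=(A_0-e)\mathcal V$, and $A_0-e$ is bijective on $\mathcal V'$. Normalize the eigenvector to lie in $v+p\mathcal V'[[p]]$. The equation at order $p^j$ then determines the $j$-th coefficients of the eigenvector and of the eigenvalue.
\end{proof}

For $p=0$, the operator $D_1$ is triangular on Laurent monomials $x^\nu$, with the distinct diagonal entries $\sum_it^{i-1}q^{-\nu_i}$. So the lemma applies to $v=P_\lambda$ in the space of symmetric Laurent polynomials. It also applies in the larger space of series whose exponents are bounded above in the dominance order. That space contains the coefficients of the series used in \cite[\S4.4]{FHHSY}, so the two definitions of $\varepsilon_\lambda(p,n)$ agree. Similarly, at $p=0$ we have
\begin{equation}\label{eq:Mac}
E_1P_\nu=e_\nu(0)P_\nu,\qquad e_\nu(0)=(1-t)\sum_{i\ge1}t^{i-1}q^{-\nu_i}
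\end{equation}
by \cite[\S1.3]{FHHSY}. These eigenvalues are distinct for distinct partitions $\nu$.

\begin{proof}[Proof of Theorem \ref{thm:formal}]
Each coefficient of $p^j$ in $g(z)$ is a rational function with poles only at $0$, $\infty$ and the $x_i$. The expansion of $g$ at $z=\infty$ is $M(z)$, and at $z=0$ it is $t^nM(z/p)$. The residue theorem gives $\kappa_0D_1F=A(t^n)F$ for $F\in\calP$, where
\[
A(u)=[M(z)S(z)]_1-u\,[M(z/p)S(z)]_1 .
\]
This operator acts on $\calP[u][[p]]$ and does not involve $n$.

Let $\mathcal R$ be the local ring of $\bbF[u]$ at $u=0$. Put $m=|\lambda|$ and $\mathcal V=\mathcal R\otimes\bigoplus_{j\ge0}\calP_{m+j,j}$. Let $A_0$ be the value of $A(u)$ at $p=0$. At $p=0$, the factor $M(z)$ contains only the $X_k$ and $M(z/p)$ only the $X_{-k}$. Hence $A_0$ does not increase $j$, and $A_0P_\lambda=(e_\lambda(0)-u)P_\lambda$.

By Lemma \ref{lem:sep},
\begin{equation}\label{eq:A0}
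A(0)=\kappa_1\,\Psi\sfW\,(E_1\otimes1)\,(\Psi\sfW)^{-1}.
\end{equation}
So for $u=0$ the eigenvalues of $A_0$ are the $e_\nu(0)$ with $|\nu|=m+j$, and $e_\lambda(0)$ occurs exactly once. On each finite piece $j\le j_0$ of $\mathcal V/\mathcal RP_\lambda$, the determinant of $A_0-e_\lambda(0)+u$ is therefore a unit of $\mathcal R$. Lemma \ref{lem:RS} gives an eigenvector $P_\lambda+O(p)$ of $A(u)$ over $\mathcal R$. Write its eigenvalue as $\kappa_1\sum_jp^j\varepsilon_{\lambda,j}(u)$.

Only finitely many denominators occur up to a given order in $p$. Hence we can put $u=t^n$ for large $n$, and we obtain an eigenfunction of $\kappa_0D_1$ to that order. We can also put $u=0$ and compare with \eqref{eq:A0}. The uniqueness in Lemma \ref{lem:RS} gives both assertions.
\end{proof}

\section{Baxter operator, Gaussian limit, and proof of Theorem \ref{thm:main}}\label{sec:main}

We assume \eqref{eq:range} throughout this section. The expansion
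$\log\Gamma(y)=\sum_k(y^k-(pq/y)^k)/k(1-p^k)(1-q^k)$ gives
\begin{equation}\label{eq:exp}
\begin{split}
d\mu_n&=\exp\Bigl(\sum_k\Bigl(\frac1k-(1+s^k)\alpha_k\Bigr)|X_k|^2\Bigr)\,d\mathrm{Haar}_n,\\
K_b(x,y)&=\exp\Bigl(\sum_k\alpha_k\bigl(b^kX_kY_{-k}+c^kX_{-k}Y_k\bigr)\Bigr).
\end{split}
\end{equation}
Here $\mathrm{Haar}_n$ is the law of the eigenvalues of a Haar unitary matrix, and the $Y_k$ are the power sums of $y$. Note that $k\alpha_k\to1$ exponentially fast. By \eqref{eq:exp}, $K$ is a continuous positive definite kernel. So $Q\ge0$, and $\Tr Q=\int K(x,x)\,d\mu_n$ by Mercer's theorem. Clearly $Q$ preserves the momentum.

\subsection{Commutation with $Q$}
Let $\calO_d$ be the space of symmetric holomorphic functions of momentum $d$ on the domain $|x_i/x_j|<1/s$. It contains $J_n\calP_{m,m'}$ when $m-m'=d$. If $f\in\calH_n$ has momentum $d$, then $Qf$ is holomorphic for $s^{1/2}<|x_i|<s^{-1/2}$, so $Qf\in\calO_d$ by homogeneity. For $f\in\calO_d$ the function $D_rf$ is holomorphic near $\bbT^n$. Indeed $q^{-1}<s^{-1}$, and the poles at $x_i=x_j$ cancel by symmetry.

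We use the kernel identity \cite{KN,R2}: the function
\[
\Phi(x,y)=\prod_{i,j}\frac{\Gamma(bx_iy_j)}{\Gamma(tbx_iy_j)}=K_b(x,y^{-1})
\]
satisfies $D_{r,x}\Phi=D_{r,y}\Phi$ for all $r$.

\begin{lem}\label{lem:comm}
The operator $D_r$ is symmetric on $\calO_d$, and $D_rQf=QD_rf$ for $f\in\calO_d$.
\end{lem}

\begin{proof}
Let $f_1,f_2$ be symmetric and holomorphic near $\{1\le|x_i|\le q^{-1}\}$. We claim that
\begin{equation}\label{eq:adj}
\int(D_rf_1)(x)f_2(x^{-1})\,d\mu_n=\int f_1(x)(D_rf_2)(x^{-1})\,d\mu_n .
\end{equation}
Consider the term of $D_r$ indexed by $I$. A pair $i\in I$, $j\notin I$ contributes to the product of its coefficient with the weight the factor
\[
\frac{\Gamma(qtz)\Gamma(t/z)}{\Gamma(qz)\Gamma(1/z)},\qquad z=x_j/x_i .
\]
This is holomorphic for $t<|z|<1/qt$. So we can move all the $x_i$, $i\in I$, simultaneously to $|x_i|=q$, and then substitute $x_i\to qx_i$. This replaces $z$ by $z/q$, which has the same effect on the factor as $z\mapsto1/z$. We obtain the term of the right side indexed by $I$, and \eqref{eq:adj} follows. Since the parameters are real, $D_r$ is symmetric.

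Next let $|x_i|=q^{1/2}$ for all $i$. As $s<q$, we may apply $D_{r,x}$ under the integral defining $Qf$. For the same reason, $f_2=\Phi(x,\cdot)$ is allowed in \eqref{eq:adj}. The kernel identity and \eqref{eq:adj} give $D_rQf(x)=QD_rf(x)$. By homogeneity this holds on $\bbT^n$ as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (i)]
An eigenspace of $Q$ with nonzero eigenvalue and momentum $d$ is finite-dimensional and lies in $\calO_d$. By Lemma \ref{lem:comm}, the $D_r$ act on it as self-adjoint operators. So do the $\ol D_r=q^dD_{n-r}$.

To see that they commute, we show that the operators $D_rQ$ commute in momentum $d$. Fix $q$, $t$ and a continuous function $f$ of momentum $d$. The kernel $D_{r,x}K(x,y)$, taken on $|x_i|=q^{1/2}$ and $|y_j|=1$, is continuous and is real analytic in $p\in(0,t)$. So is the density of $\mu_n$. Hence $[D_rQ,D_{r'}Q]f$ is real analytic in $p$. If $p$ is so small that $s<q^2$, then $Q^2f$ admits two successive shifts. In that case $D_rQD_{r'}Qf=D_rD_{r'}Q^2f$, and the commutator vanishes by \cite{R1}. It therefore vanishes for all $p\in(0,t)$.
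\end{proof}

\subsection{The Gaussian limit}
Define $\mu_\infty$, $Q_\infty$ and $J_\infty$ by \eqref{eq:exp} and the formula for $J_n$, now taking the $X_k=\ol{X_{-k}}$ to be independent complex Gaussians with $\bbE|X_k|^2=k$. Thus
\[
d\mu_\infty=\prod_ke^{-(1+s^k)\alpha_k|X_k|^2}\frac{d^2X_k}{\pi k}.
\]

\begin{lem}\label{lem:Mehler}
The map $J_\infty$ is an isometry, $Q_\infty J_\infty=\varrho_{m+m'}J_\infty$ on $\calP_{m,m'}$, and
\[
\int K(X,X)\,d\mu_\infty=\sum_{m,m'}\varrho_{m+m'}\dim\calP_{m,m'} .
\]
\end{lem}

\begin{proof}
We have $\Psi^2d\mu_\infty=\prod_ke^{-w_k|X_k|^2}d^2X_k/\pi k$, and $\sfW$ is the Wick ordering for this measure. This gives the first claim.

For the second, work with one mode $k$ and let $\tilde b=s^{k/2}$. The generating function of the images of the monomials is
\[
G_{u,v}(X)=\exp\bigl(\tilde b^2\alpha_k|X|^2+uX+v\ol X-uv/w_k\bigr).
\]
A Gaussian integration gives
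\[
\int e^{\tilde b\alpha_k(X\ol Y+\ol XY)}\,G_{u,v}(Y)\,e^{-(1+\tilde b^2)\alpha_k|Y|^2}\frac{d^2Y}{\pi k}
=\frac1{k\alpha_k}\,G_{\tilde bu,\tilde bv}(X).
\]
Since $\prod_k(k\alpha_k)^{-1}=\varrho_0$, the second claim follows. Both sides of the last claim equal $\varrho_0\prod_k(1-s^{k/2})^{-2}$.
\end{proof}

\subsection{Approximate eigenvectors}

\begin{prop}\label{prop:quasi}
There is $\delta=\delta(p,q,t)>0$ such that, for fixed $F,G\in\calP_{m,m'}$ and fixed $r$, each of the following is $O(e^{-\delta n})$:
\begin{align*}
&\text{(a) }\ \langle J_nF,J_nG\rangle-\langle F,G\rangle,&
&\text{(b) }\ \|(Q-\varrho_{m+m'})J_nF\|,\\
&\text{(c) }\ \Tr Q-\textstyle\sum_{l,l'}\varrho_{l+l'}\dim\calP_{l,l'},&
&\text{(d) }\ \|\kappa^rD_rJ_nF-J_n(E_r\otimes1)F\|.
\end{align*}
\end{prop}

\begin{proof}
Put $f=J_nF$. By \eqref{eq:exp}, the four quantities
\[
\langle f,J_nG\rangle,\qquad\langle Qf,f\rangle,\qquad\langle Qf,Qf\rangle,\qquad\Tr Q
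\]
are expectations, over at most three independent unitary matrices, of the type considered in Lemma \ref{lem:Szego}. With $\tilde b=s^{k/2}$, the Hermitian forms $1-G_k$ of that lemma are $k\alpha_k$ times, respectively,
\begin{gather*}
(1-\tilde b^2)|X|^2,\qquad |Y-\tilde bX|^2+(1-\tilde b^2)|X|^2,\\
|Y-\tilde bX|^2+|Y'-\tilde bX|^2+(1-\tilde b^2)|X|^2,\qquad(1-\tilde b)^2|X|^2 .
\end{gather*}
All are positive definite, and $G_k\to0$ exponentially. So the four quantities differ from their Gaussian values by exponentially small amounts. Lemma \ref{lem:Mehler} now gives (a), (c) and the square of (b).

For (d), split each contour in Lemma \ref{lem:contour} into its two circles. By Lemma \ref{lem:sep}, the term in which all $|z_h|=R$ equals $\kappa_1^rJ_n(E_r\otimes1)F$. In every other term some $z_h$ lies on the inner circle. On that circle write
\[
\frac{\theta(tx_j/z)}{\theta(x_j/z)}=-\frac z{x_j}\,\frac{\theta(tx_j/z)}{\theta(z/x_j)}.
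\]
Formula \eqref{eq:logtheta} applies to both theta functions on the right, and the prefactors contribute $R^{-n}$ in modulus. So each remaining term is bounded pointwise by $R^{-n}$ times an integral over $z$ of
\[
\Bigl|\Psi\cdot P_z\cdot\exp\Bigl(\sum_{k\ne0}\xi_k(z)X_k\Bigr)\Bigr| .
\]
Here $P_z\in\calP$ has bounded degree and coefficients, and $\xi_k(z)$ decays exponentially in $|k|$. These bounds are uniform in $z$ and $n$. By Lemma \ref{lem:Szego}, such functions are uniformly bounded in $L^2(\mu_n)$. Hence (d) is $O(R^{-n})$.
\end{proof}

\subsection{The final step}
\begin{proof}[Proof of Theorem \ref{thm:main} (ii) and (iii)]
Fix $N_0$. By (a) and (b), for each pair with $m+m'\le N_0$, the operator $Q$ has at least $\dim\calP_{m,m'}$ eigenvalues of momentum $m-m'$ within $O(e^{-\delta n})$ of $\varrho_{m+m'}$. Select this many for each pair. Different pairs give different momenta or disjoint intervals. By (c) and $Q\ge0$, the sum of all the other eigenvalues is at most
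\[
\sum_{m+m'>N_0}\varrho_{m+m'}\dim\calP_{m,m'}+o(1).
\]
This is as small as we wish when $N_0$ is large. We conclude that (iii) holds. We also conclude that, for fixed $m,m'$ and large $n$, $\dim\calH_n^{m,m'}=\dim\calP_{m,m'}$ and $Q=\varrho_{m+m'}+O(e^{-\delta n})$ on $\calH_n^{m,m'}$.

Let $\Pi$ be the orthogonal projection onto $\calH_n^{m,m'}$. In momentum $m-m'$, the rest of the spectrum of $Q$ stays at a fixed positive distance from $\varrho_{m+m'}$. So (b) gives $\Pi J_n=J_n+O(e^{-\delta n})$ on $\calP_{m,m'}$. By (a),
\[
\calU_n=\Pi J_n(J_n^*\Pi J_n)^{-1/2}
\]
is a unitary isomorphism, and it equals $J_n+O(e^{-\delta n})$.

The operator $D_r$ is symmetric on $\calO_{m-m'}$ and preserves $\calH_n^{m,m'}$. Hence $\Pi D_rJ_n=D_r\Pi J_n$, and (d) gives
\[
\kappa^rD_r\,\Pi J_n=\Pi J_n(E_r\otimes1)+O(e^{-\delta n}).
\]
Multiplying on the left by the inverse of $\Pi J_n$ shows that $\kappa^rD_r$ is bounded on $\calH_n^{m,m'}$ uniformly in $n$. We may therefore replace $\Pi J_n$ by $\calU_n$, which is the assertion on $D_r$. Finally, the map $x\mapsto x^{-1}$ is unitary, commutes with $Q$, and corresponds under $J_n$ to the exchange of $\calF$ and $\ol\calF$. This gives the assertion on $\ol D_r$.
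\end{proof}

\section{Proof of Theorem \ref{thm:CS}}\label{sec:CS}

Here the norms are those of $L^2(\nu_n)$, and $C$ denotes constants independent of $n$. We have $\langle Lf,f\rangle=\int|\nabla f|^2d\nu_n$. The operator $L$ is diagonal in the Laurent Jack polynomials \cite[VI.10]{M}, with eigenvalues
\[
\sum_i\lambda_i^2+\beta\sum_{i<j}(\lambda_i-\lambda_j)\qquad(\lambda_1\ge\dots\ge\lambda_n,\ \lambda_i\in\mathbb Z).
\]
Let the positive and negative entries of $\lambda$ sum to $m$ and $-m'$, and put $d=m-m'$. The eigenvalue is at least
\[
\frac\beta2\sum_i|n\lambda_i-d|\ge\frac{\beta n}2\,(m+m'-|d|).
\]
For fixed $m,m'$ it equals $\beta n(m+m')+O(1)$. So in momentum $d$, the spectrum of $L$ below $Cn$ consists of clusters of $\dim\calP_{m,m'}$ eigenvalues at $\beta n(m+m')+O(1)$.

\subsection{A relative bound}

\begin{lem}\label{lem:rel}
There is $\epsilon>0$ such that $\int e^{\epsilon|X_k|^2/k^2}d\nu_n\le C$ for all $k$ and $n$. For $f$ of definite momentum,
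\[
|\langle Vf,f\rangle|\le C\bigl(\|f\|^2+n^{-1}\langle Lf,f\rangle\bigr).
\]
\end{lem}

\begin{proof}
Symmetric rotation invariant functions, such as $|f|$ and $|X_k|$, can be integrated over the simplex $\phi_1<\dots<\phi_n<\phi_1+2\pi$, $\sum_i\phi_i=0$. There the Hessian of minus the logarithm of the density is
\[
\frac\beta2\sum_{i<j}\frac{(v_i-v_j)^2}{\sin^2((\phi_i-\phi_j)/2)}\ge\frac{\beta n}2\,|v|^2 .
\]
Hence the logarithmic Sobolev inequality
\[
\operatorname{Ent}(h^2)\le\frac4{\beta n}\int|\nabla h|^2d\nu_n
\]
holds for such functions \cite{BL}. The function $|X_k|$ is $k\sqrt n$-Lipschitz. By Herbst's argument, $|X_k|/k$ is sub-Gaussian about its mean, uniformly in $k$ and $n$.

The mean of $|X_k|/k$ is bounded. For $k\ge n$ this follows from $|X_k|\le n$. For $k<n$, every $\lambda$ of momentum $k$ is nonconstant, so $\beta(n-1)\|X_k\|^2\le\langle LX_k,X_k\rangle=k^2n$. This proves the first claim.

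By convexity, $\int e^{\epsilon'|V|}d\nu_n\le C$ for some $\epsilon'>0$. For $\|f\|=1$, the entropy inequality gives
\[
\epsilon'\int|V||f|^2d\nu_n\le\operatorname{Ent}(|f|^2)+\log\int e^{\epsilon'|V|}d\nu_n,
\]
and the second claim follows.
\end{proof}

By the min-max principle, $H$ has the same clusters as $L$, with the same dimensions. It remains to locate the eigenvalues inside each cluster.

\subsection{The operator inside a cluster}
We use the description of $L$ on $\calP$ with $n$ as a parameter, as in \cite{SV}. For $k>0$,
\[
LX_k=\beta knX_k+(1-\beta)k^2X_k+\beta k\sum_{l=1}^{k-1}X_lX_{k-l},
\]
and similarly for $X_{-k}$. Also $\nabla X_k\cdot\nabla X_l=-klX_{k+l}$ with $X_0=n$. Therefore, as an operator on $\calP$,
\[
L=n\sum_k\bigl(\beta k(X_k\partial_k+X_{-k}\partial_{-k})-2k^2\partial_k\partial_{-k}\bigr)+\sfM_0\otimes1+1\otimes\sfM_0+L',
\]
where $L'$ is independent of $n$ and lowers the total degree.

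In this section put $\sfW=\exp(-\sum_k\frac k\beta\partial_k\partial_{-k})$, and give $\calP$ the product in which $\|1\|=1$ and the adjoint of $X_{\pm k}$ is $\frac k\beta\partial_{\pm k}$. Conjugation by $\sfW$ turns the coefficient of $n$ into $\beta$ times the degree. So on $\bigoplus_{j\ge0}\calP_{m-j,m'-j}$ the operator $\sfW^{-1}L\sfW$ is block triangular. Its diagonal blocks are $\beta n(m+m'-2j)+O(1)$, and its other blocks are $O(1)$. Hence there is a map $\iota_n=\sfW+O(1/n)$ from $\calP_{m,m'}$ to this sum such that
\begin{equation}\label{eq:iota}
L\,\iota_n=\iota_n\bigl(\beta n(m+m')+\sfM_0\otimes1+1\otimes\sfM_0\bigr).
\end{equation}

Next we compute moments. Let $G$ be a monomial with a bounded number of factors, and let $k$ and the indices in $G$ be at most $k_0$ in modulus. Divide the identity $\int(LX_k)G\,d\nu_n=\int\nabla X_k\cdot\nabla G\,d\nu_n$ by $\beta|k|n$ and apply Lemma \ref{lem:rel}. We obtain
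\[
\int X_kG\,d\nu_n=\frac{|k|}\beta\int\partial_{-k}G\,d\nu_n+O(k_0^C/n).
\]
By induction, the moments of the $X_k$ agree up to $O(k_0^C/n)$ with those of independent complex Gaussians of variance $k/\beta$. The operator $\sfW$ is the Wick ordering for these Gaussians. So $\iota_n:\calP_{m,m'}\to L^2(\nu_n)$ is an isometry up to $O(1/n)$.

The part of $\sfW^{-1}X_kX_{-k}\sfW$ which preserves the degree is $\frac k\beta(X_k\partial_k+X_{-k}\partial_{-k}+1)$. Sum over $k$ with the exponentially decaying coefficients of $V$, and use $1+2p^k/(1-p^k)=(1+p^k)/(1-p^k)$. With $H'=H-\beta n(m+m')$, equation \eqref{eq:iota} then gives
\[
\langle H'\iota_nF,\iota_nG\rangle=\bigl\langle(\sfM_p\otimes1+1\otimes\sfM_p+e_0)F,G\bigr\rangle+O(1/n)
\]
for $F,G\in\calP_{m,m'}$. By \eqref{eq:iota} and Lemma \ref{lem:rel}, we also have $\|H'\iota_nF\|=O(1)$.

Let $\Pi$ be the spectral projection of $H$ for the cluster $(m,m')$. For large $n$, the rest of the spectrum of $H'$ in this momentum is at distance at least $\beta n$ from $0$. Hence $\|(1-\Pi)\iota_nF\|=O(1/n)$, and
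\[
\langle H'\iota_nF,\iota_nG\rangle-\langle H'\Pi\iota_nF,\Pi\iota_nG\rangle
=\langle H'\iota_nF,(1-\Pi)\iota_nG\rangle=O(1/n).
\]
The map $\Pi\iota_n$ is an isometry up to $O(1/n)$, and it is onto the cluster since the dimensions agree. The eigenvalues of $H'$ on the cluster are thus those of the self-adjoint operator $\sfM_p\otimes1+1\otimes\sfM_p+e_0$, up to $O(1/n)$. This proves Theorem \ref{thm:CS}.

\section{Hall--Littlewood operators and proof of Theorem \ref{thm:GG}}\label{sec:GG}

\subsection{The finite $n$ scalar product}
For a symmetric Laurent polynomial $f$ and $|t|<1$, set
\[
\ell_n^t(f)=\int f\exp\Bigl(\sum_k\frac{t^k}k|X_k|^2\Bigr)d\mathrm{Haar}_n
=\frac1{n!(1-t)^n}\biggl[f\prod_{i\ne j}\frac{1-x_i/x_j}{1-tx_i/x_j}\biggr]_1 .
\]
In this section $P_\lambda,Q_\lambda\in\calF$ denote the Hall--Littlewood functions. They are dual bases for the scalar product $\langle\ ,\ \rangle_t$ of \cite[III.4]{M}. A bar denotes the substitution $X_k\mapsto X_{-k}$, and $(t;t)_r=\prod_{i=1}^r(1-t^i)$. The orthogonality relation on the torus \cite[VI.9, case $q=0$]{M} reads
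\begin{equation}\label{eq:HL}
\ell_n^t(P_\lambda\ol{Q_\mu})=\frac{\delta_{\lambda\mu}}{(t;t)_{n-\ell(\lambda)}},
\end{equation}
where the right side is $0$ if $\ell(\lambda)>n$. In particular $\ell_n^t(f)$ is rational in $t$.

Put $\tau=t^{-1}$. The vertex operator of \cite[\S1.3]{FHHSY}, at $q=0$, is
\[
\zeta(z)=\exp\Bigl(\sum_k\frac{1-\tau^k}kX_kz^k\Bigr)\exp\Bigl(-\sum_kz^{-k}\partial_k\Bigr).
\]
Its constant term $\zeta_0$ satisfies $\zeta_0P_\lambda=\tau^{\ell(\lambda)}P_\lambda$. This is \eqref{eq:Mac} with $q,t$ inverted and then $q=0$.

\begin{prop}\label{prop:proj}
For $f,g\in\calF$ we have $\ell_n^t(f\ol g)=(t;t)_\infty^{-1}\langle\Pi_nf,g\rangle_t$, where
\[
\Pi_n=\sum_{r\ge0}t^{nr}\,\ell_r^\tau\bigl(:\zeta(z_1)\cdots\zeta(z_r):\bigr).
\]
Here $\ell_r^\tau$ acts on the variables $z$, and the sum converges $t$-adically in each degree.
\end{prop}

\begin{proof}
The right side of \eqref{eq:HL} is $\delta_{\lambda\mu}(t^{n+1-\ell(\lambda)};t)_\infty/(t;t)_\infty$ in all cases. So the formula holds with $\Pi_n$ replaced by
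\[
(t^{n+1}\zeta_0;t)_\infty=\sum_{r\ge0}\frac{t^{nr}\zeta_0^r}{(\tau;\tau)_r},
\]
where we used Euler's identity. Normal ordering gives
\[
\zeta_0^r=\biggl[\prod_{i<j}\frac{1-z_j/z_i}{1-\tau z_j/z_i}:\zeta(z_1)\cdots\zeta(z_r):\biggr]_1 .
\]
For $|\tau|<1$ we may symmetrize in $z$. By \cite[III (1.4)]{M}, the average of the product over $i<j$ under permutations is
\[
\frac{(\tau;\tau)_r}{r!(1-\tau)^r}\prod_{i\ne j}\frac{1-z_i/z_j}{1-\tau z_i/z_j}.
\]
Hence $\zeta_0^r=(\tau;\tau)_r\,\ell_r^\tau(:\zeta(z_1)\cdots\zeta(z_r):)$. The matrix elements of both sides are rational in $\tau$, so the restriction $|\tau|<1$ can be dropped.
\end{proof}

\subsection{The trace}
\begin{proof}[Proof of Theorem \ref{thm:GG}]
Put $g_k=1-B(y^k)$, and let $\ell_{\mathbf n}^t=\bigotimes_i\ell_{n_i}^t$. By definition,
\begin{equation}\label{eq:In}
I_{\mathbf n}(t,B)=\ell_{\mathbf n}^t\Bigl(\exp\sum_k\frac{1-t^k}k\sum_{i,j}(g_k)_{ij}X_k^{(i)}X_{-k}^{(j)}\Bigr).
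\end{equation}
Each coefficient in $y$ involves finitely many monomials in the $X^{(i)}_{\pm k}$, so it is rational in $t$.

Let $\hat g$ be the substitution $X_k^{(j)}\mapsto\sum_i(g_k)_{ij}X_k^{(i)}$ on $\calF^{\otimes d}$. By the Cauchy identity, the exponential in \eqref{eq:In} is $\sum_{\boldsymbol\lambda}(\hat gP_{\boldsymbol\lambda})\ol{Q_{\boldsymbol\lambda}}$, summed over $d$-tuples of partitions. Proposition \ref{prop:proj} gives
\begin{equation}\label{eq:tr}
I_{\mathbf n}(t,B)=(t;t)_\infty^{-d}\,\Tr\bigl((\Pi_{n_1}\otimes\dots\otimes\Pi_{n_d})\,\hat g\bigr).
\end{equation}
The operator $\hat g$ has order at least $m$ in $y$ on vectors of degree $m$. So only finitely many degrees contribute to each coefficient, and the trace commutes with the sum over $\mathbf r$.

For one mode, with vectors $u,v$ and a matrix $g$, we have
\[
\Tr\bigl(e^{u\cdot X}e^{v\cdot\partial}\hat g\bigr)=\det(1-g)^{-1}\exp\bigl(v\cdot g(1-g)^{-1}u\bigr).
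\]
For $d=1$ this is the sum $\sum_{m,j}\binom mjg^m(uv)^j/j!$. The case of diagonalizable $g$ follows, and then the general case by density.

Let $Z_k^{(i)}$ be the power sums of the $r_i$ variables $z$ attached to the $i$-th factor. In \eqref{eq:tr}, the mode $k$ has
\[
u_j=\frac{1-\tau^k}kZ_k^{(j)},\qquad v_i=-Z_{-k}^{(i)},\qquad g(1-g)^{-1}=B(y^k)^{-1}-1 .
\]
Therefore the term $\mathbf r$ of the trace is
\[
t^{\mathbf n\cdot\mathbf r}\prod_k\det B(y^k)^{-1}\cdot
\ell_{\mathbf r}^\tau\Bigl(\exp\sum_k\frac{1-\tau^k}k\sum_{i,j}\bigl(1-B(y^k)^{-1}\bigr)_{ij}Z_{-k}^{(i)}Z_k^{(j)}\Bigr).
\]
The functional $\ell_{\mathbf r}^\tau$ is invariant under $z\mapsto z^{-1}$. By \eqref{eq:In}, the last factor is $I_{\mathbf r}(\tau,B^{-1})$.
\end{proof}

Corollary \ref{cor:GL} is the case $d=1$, $B=(1-b)(1-c)/(1-p)(1-q)$. It holds for independent variables, hence also modulo $tbc=pq$. This relation is preserved by the substitution $(t,b,c;p,q)\mapsto(t^{-1},p,q;b,c)$.

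\appendix
\section{An exponential Szeg\H o estimate}\label{app}

Let $\bbE_n$ denote the expectation over $d$ independent Haar unitary matrices of size $n$, and let $\mathbf X_k\in\bbC^d$ be the vector of traces of their $k$-th powers. Under $\bbE_\infty$, the entries of the $\mathbf X_k=\ol{\mathbf X_{-k}}$, $k\ge1$, are independent complex Gaussians of variance $k$.

\begin{lem}\label{lem:Szego}
Let $0<\rho<1$. Let $G_k$ be Hermitian $d\times d$ matrices such that $1-G_k$ is positive definite and $\|G_k\|=O(\rho^k)$. Put
\[
\mathcal E=\exp\Bigl(\sum_k\frac1k\mathbf X_k^*G_k\mathbf X_k+\sum_{k\ne0}\xi_k\cdot\mathbf X_k\Bigr).
\]
There is $\delta>0$ with the following property. For every polynomial $P$ in the entries of the $\mathbf X_{\pm k}$ and every constant $C$,
\[
\bbE_n[P\mathcal E]=\bbE_\infty[P\mathcal E]+O(e^{-\delta n})
\]
uniformly for $|\xi_k|\le C\rho^{|k|}$, and both expectations are uniformly bounded.
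\end{lem}

\begin{proof}
By Cauchy's formula in finitely many of the $\xi_k$, we may take $P=1$.

First consider one matrix. Write $X_\lambda=\prod_iX_{\lambda_i}$ and $z_\lambda=\prod_kk^{m_k}m_k!$, where $m_k$ is the multiplicity of $k$ in $\lambda$. The Frobenius formula gives, as in \cite{DE},
\[
\bbE_n[X_\lambda\ol{X_\mu}]=\sum_{\ell(\nu)\le n}\chi^\nu(\lambda)\chi^\nu(\mu)
\]
if $|\lambda|=|\mu|$, and $0$ otherwise. Without the restriction on $\ell(\nu)$, the sum is $\delta_{\lambda\mu}z_\lambda$, which is the Gaussian moment. Hence $\bbE_n$ and $\bbE_\infty$ agree on polynomials of degree at most $2n$. Also $\bbE_n|X_\lambda|^2\le z_\lambda$. Expanding the exponential, we get
\begin{equation}\label{eq:bound}
\bbE_n\exp\Bigl(\sum_k\frac{\gamma_k}k|X_k|^2\Bigr)\le\prod_k(1-\gamma_k)^{-1}\qquad(0\le\gamma_k<1)
\end{equation}
for all $n\le\infty$.

Let $\mathcal E(\sigma)$ be obtained from $\mathcal E$ by replacing $G_k$ with $\sigma^{2k}G_k$ and $\xi_k$ with $\sigma^{|k|}\xi_k$. Choose a thin convex neighbourhood $\Omega\subset\bbC$ of $[0,1]$ on which $|\sigma|<\rho^{-1/4}$ and $\operatorname{Re}(\sigma^{2k})G_k\le\gamma_k$, for exponentially decaying numbers $0\le\gamma_k<1$. This is possible because only finitely many $k$ impose a condition. On $\Omega$ we have, for any $\epsilon>0$,
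\[
|\sigma^{|k|}\xi_k\cdot\mathbf X_k|\le\epsilon\rho^{|k|/2}\frac{|\mathbf X_k|^2}{|k|}+\frac{C^2|k|\rho^{|k|}}{4\epsilon}.
\]
Take $\epsilon$ so small that $\gamma_k+2\epsilon\rho^{k/2}<1$ for all $k$. By \eqref{eq:bound}, the functions $\bbE_n\mathcal E(\sigma)$ are holomorphic on $\Omega$, and they are bounded uniformly in $n\le\infty$ and $\xi$.

The coefficient of $\sigma^j$ in $\mathcal E(\sigma)$ is a polynomial of degree $j$. So $\bbE_n\mathcal E(\sigma)-\bbE_\infty\mathcal E(\sigma)$ vanishes to order at least $2n$ at $\sigma=0$. Let $\varphi$ map $\Omega$ conformally onto the unit disc, with $\varphi(0)=0$. By the Schwarz lemma, the difference at $\sigma=1$ is $O(|\varphi(1)|^{2n})$. The domain $\Omega$ does not depend on $P$ or $C$.
\end{proof}

\end{document}
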